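\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\h}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\numberwithin{equation}{section}

\title[The Modica--Mortola functional with arbitrary wells]{The Modica--Mortola functional with an arbitrary set of wells: existence and failure of the $\Gamma$--limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the vectorial Modica--Mortola functional with a continuous potential $W$ on $\R^m$ whose zero set is an arbitrary compact set. We prove that it $\Gamma$--converges to Ambrosio's metric total variation if and only if the quotient of the zero set under the degenerate geodesic distance is purely $2$--unrectifiable. In particular, the $\Gamma$--limit exists for every continuous $W$ when $m\le2$, and for every $W$ of class $C^{m-3,1}$ when $m\geq 3$. This smoothness is optimal: for each $m\ge3$ we construct a potential, of class $C^r$ for all $r<m-2$, for which the functional has no $\Gamma$--limit at all. We also characterize the potentials whose limit is a pure interfacial energy. The optimal smoothness for this property is $C^{2m-3,1}$.
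\end{abstract}
\maketitle

\section{Introduction}\label{intro}
This paper concerns the sharp interface limit of the vectorial Modica--Mortola functional when nothing is assumed about the shape of the set of wells. Throughout, $\Om\subset\R^n$ is a bounded Lipschitz domain with $n\ge2$, the potential $W:\R^m\to[0,\infty)$ is continuous, and its zero set $Z$ is nonempty and compact. For $\e>0$ let
\[
F_\e(u)=\int_\Om\Big(\e|\nabla u|^2+\frac1\e W(u)\Big)\,dx
\]
if $u\in H^1(\Om;\R^m)$, and let $F_\e=\infty$ on the rest of $L^1(\Om;\R^m)$. We ask whether $F_\e$ has a $\Gamma$--limit in $L^1$ as $\e\to0$, and what the limit is.

When $Z$ is finite, the limit is a weighted perimeter. This was proved in \cite{mm,modica,sternberg} for scalar maps, in \cite{ft} for vector maps with two wells, and in \cite{baldo} for finitely many wells. Wells which are curves or manifolds are studied in \cite{sternberg,lpw}. In all these cases an interface between two states $p,q\in Z$ costs
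\[
d(p,q)=\inf\Big\{2\int_0^1\sqrt{W(\gamma)}\,|\gamma'|\,dt:\ \gamma\text{ Lipschitz},\ \gamma(0)=p,\ \gamma(1)=q\Big\}
\]
per unit area.

The setting for general zero sets is due to Ambrosio \cite{ambrosio}. Identifying the points of $Z$ at $d$--distance zero gives a compact metric space $(K,d)$ and a projection $\pi:Z\to K$. Let $\A$ be the class of maps $u:\Om\to Z$ for which $\pi\circ u$ has bounded variation. There are two natural candidates for the limit, the total variation and its jump part:
\[
F_0(u)=|D(\pi\circ u)|(\Om),\qquad F_J(u)=\int_{J_u}d(u^+,u^-)\,d\h^{n-1}.
\]
Both are set equal to $\infty$ outside $\A$; precise definitions are in Section \ref{pre}. In \cite[Section 4]{ambrosio}, Ambrosio bounded the energy from below by the total variation and obtained a $\Gamma$--convergence theorem which allows wells of any dimension. That theorem is often quoted as the solution of the general vectorial problem, see for instance \cite{pol}. As we show below, however, no $\Gamma$--convergence theorem can hold without some restriction on $W$ or $Z$.

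Our first result gives the exact restriction under which each candidate is the limit. Recall that $K$ is \emph{purely $\ell$--unrectifiable} if $\h^\ell(f(A))=0$ for every $A\subset\R^\ell$ and every Lipschitz map $f:A\to K$.

\begin{theorem}\label{t1}
\begin{enumerate}[(i)]
\item The functionals $F_\e$ $\Gamma$--converge to $F_0$ if and only if $K$ is purely $2$--unrectifiable.
\item They $\Gamma$--converge to $F_J$ if and only if $K$ is purely $1$--unrectifiable.
\end{enumerate}
\end{theorem}

The lower bound by $F_0$ is Ambrosio's, and we claim no novelty for convergence to $F_J$ when $K$ is small, for example countable. In part (i) the limit can have absolutely continuous and Cantor parts, and the work lies in recovering these parts by sharp interfaces with no loss of energy. We do this by sampling $u$ on randomly translated grids, a device used for example in \cite{chambolle}. The grids are oriented by means of Alberti's rank--one theorem \cite{alberti}, as in the piecewise affine approximation of \cite{kr}. For Euclidean targets, the loss caused by gradients of higher rank in piecewise constant approximation is analyzed in \cite{bi}.

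The size of $K$ is controlled by the smoothness of $W$. Indeed, $K$ is the quotient Aubry set of a mechanical Lagrangian, and the Hausdorff measure of such quotients was estimated by Fathi, Figalli and Rifford \cite{ffr}. Their argument and Theorem \ref{t1} give a result with no hypothesis on the geometry of $Z$.

\begin{theorem}\label{t2}
\begin{enumerate}[(i)]
\item If $m\le2$, or if $m\geq 3$ and $W\in C^{m-3,1}_{\rm loc}$, then $F_\e$ $\Gamma$--converges to $F_0$.
\item If $m=1$, or if $m\ge2$ and $W\in C^{2m-3,1}_{\rm loc}$, then $F_\e$ $\Gamma$--converges to $F_J$.
\end{enumerate}
\end{theorem}

Our main result is that below the first of these thresholds the $\Gamma$--limit need not exist. Here $C^r$ stands for $C^{k,\alpha}_{\rm loc}$ with $r=k+\alpha$ and $0\le\alpha<1$.

\begin{theorem}\label{t3}
\begin{enumerate}[(i)]
\item For every $n\ge2$ and $m\ge3$ there is a potential $W$, of class $C^r$ for all $r<m-2$, such that $F_\e$ has no $\Gamma$--limit as $\e\to0$, whatever the domain $\Om\subset\R^n$.
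\item For every $m\ge2$ there is a potential $W$, of class $C^r$ for all $r<2m-2$, such that $F_\e$ $\Gamma$--converges to $F_0$ and $0<F_0(u)<\infty$ for some continuous map $u$. In particular $F_0\ne F_J$.
\end{enumerate}
Both potentials have compact zero set and grow quadratically at infinity.
\end{theorem}

To our knowledge, (i) is the first example of a fixed continuous potential, independent of $x$ and $\e$, for which the Modica--Mortola functional fails to $\Gamma$--converge. Its zero set contains a fractal surface, which is the limit of smooth sheets folded on smaller and smaller scales. Along one sequence of values of $\e$, a map can lie on one of the sheets and balance its gradient and potential energies there. Along another sequence no sheet is suitable, and the energy is larger by a fixed amount.

The construction is in the tradition of Whitney's example \cite{whitney} and of snowflake embeddings \cite{dt}. Potentials whose quotient $K$ is an interval were found by Mather \cite{mather}, so part (ii) is essentially a consequence of his examples and Theorem \ref{t1}. We include it because our construction gives it with no further work.

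Section \ref{pre} contains the definitions and the tools from the theory of $BV$ maps. In Section \ref{bounds} we prove lower and upper bounds which hold for every potential. Theorems \ref{t1}, \ref{t2} and \ref{t3} are proved in Sections \ref{gproof}, \ref{smooth} and \ref{example}. The elementary folding map used in Section \ref{example} is built in the appendix.

\section{Notation and Preliminaries}\label{pre}
For a matrix $A$, we write $|A|$ for the Frobenius norm and $\|A\|$ for the operator norm. A \emph{frame} is an orthonormal basis $(e_1,\dots,e_n)$ of $\R^n$. The open $s$--neighborhood of a set $U$ is denoted by $(U)_s$. For $BV$ functions we follow \cite{afp}.

The lower and upper $\Gamma$--limits are
\begin{align*}
F^-(u)&=\inf\Big\{\liminf_{k\to\infty}F_{\e_k}(u_k):\ \e_k\to0,\ u_k\to u\text{ in }L^1\Big\},\\
F^+(u)&=\inf\Big\{\limsup_{\e\to0}F_{\e}(u_\e):\ u_\e\to u\text{ in }L^1\Big\}.
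\end{align*}
They are lower semicontinuous in $L^1$, and the $\Gamma$--limit exists precisely when $F^-=F^+$; see \cite{dalmaso}. We write $F_\e(\cdot\,;U)$ and $F^+(\cdot\,;U)$ when $\Om$ is replaced by an open set $U$.

Fix a dense sequence $(z_i)$ in $Z$ and set
\[
\p_i(p)=\min\{d(p,z_i),\operatorname{diam}K\},\qquad p\in\R^m .
\]
These functions are bounded and satisfy
\begin{equation}\label{lip}
|\p_i(p)-\p_i(q)|\le d(p,q)\le2|p-q|\max_{[p,q]}\sqrt W .
\end{equation}
We also regard them as functions on $K$. Since
\begin{equation}\label{sup}
d(p,q)=\sup_i|\p_i(p)-\p_i(q)|\qquad\text{for }p,q\in Z,
\end{equation}
they embed $K$ isometrically in $\ell^\infty$.

The class $\A$ consists of the maps $u\in L^1(\Om;\R^m)$ such that $u\in Z$ a.e., every $\p_i\circ u$ belongs to $BV(\Om)$, and a single finite measure dominates all the measures $|D(\p_i\circ u)|$. The least such measure is denoted by $\mu_u$. It is the total variation $|D(\pi\circ u)|$ of \cite{ambrosio}, and $F_0(u)=\mu_u(\Om)$.

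For $u\in\A$ we write
\[
D(\p_i\circ u)=g_i\,\mu_u,\qquad \rho_x(\xi)=\sup_i|g_i(x)\cdot\xi|\quad(\xi\in\R^n).
\]
By the minimality of $\mu_u$, we have $\sup_i|g_i(x)|=1$ for $\mu_u$--a.e.\ $x$. At such a point $\rho_x$ is a seminorm whose maximum on the unit sphere is $1$. We call the dimension of the span of the vectors $g_i(x)$ the \emph{rank of $u$ at $x$}. We say that $u$ \emph{has rank one} if this dimension is $1$ for $\mu_u$--a.e.\ $x$.

Let $J_u$ be the union of the jump sets of the functions $\p_i\circ u$. On $J_u$ we put $d(u^+,u^-)=\sup_i|(\p_i\circ u)^+-(\p_i\circ u)^-|$, which is the distance between the two traces of $\pi\circ u$. The diffuse part of the derivative of a $BV$ function, that is, the sum of its absolutely continuous and Cantor parts, vanishes on sets of $\sigma$--finite $\h^{n-1}$ measure. Hence
\begin{equation}\label{jump}
F_J(u)=\mu_u(J_u),
\end{equation}
and $F_J(u)=F_0(u)$ if and only if no $D(\p_i\circ u)$ has a diffuse part.

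We use the following two known results. The second follows from the area formula for Lipschitz maps into $\ell^\infty$, whose metric differential is $\xi\mapsto\sup_i|\nabla f_i\cdot\xi|$ almost everywhere.

\begin{lemma}[Alberti \cite{alberti}]\label{alb}
If $v\in BV(\Om;\R^2)$, then the matrix $dDv/d|Dv|$ has rank one almost everywhere with respect to the singular part of $|Dv|$.
\end{lemma}

\begin{lemma}[\cite{kirchheim,ak}]\label{area}
Let $A\subset\R^\ell$ be compact, let $f:A\to K$ be Lipschitz, and let $f_i$ be a Lipschitz extension of $\p_i\circ f$ to $\R^\ell$. Then $\h^\ell(f(A))=0$ if and only if, for a.e.\ $y\in A$, the vectors $\nabla f_i(y)$ fail to span $\R^\ell$.
\end{lemma}

We also need an estimate for translations.

\begin{lemma}\label{transl}
Let $u\in\A$ and $\xi\in\R^n$. Let $A$ be a measurable set such that $A+[0,1]\xi$ is relatively compact in an open set $U\subset\Om$. Then
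\[
\int_A d\big(u(x+\xi),u(x)\big)\,dx\le\int_U\rho_x(\xi)\,d\mu_u(x).
\]
\end{lemma}
\begin{proof}
Let $v_i=(\p_i\circ u)*\omega$, where $\omega\ge0$ is a mollifier with small support. For every $i$, the function $|\nabla v_i\cdot\xi|$ is bounded by the convolution of $\omega$ with the measure $\rho_x(\xi)\,\mu_u$. Integration along segments gives
\[
\int_A\max_{i\le I}|v_i(x+\xi)-v_i(x)|\,dx\le\int_U\rho_x(\xi)\,d\mu_u(x).
\]
Remove the mollification, let $I\to\infty$, and use \eqref{sup}.
\end{proof}

\section{Lower and Upper Bounds for an Arbitrary Potential}\label{bounds}
For $u\in\A$, define
\[
N(x)=\max\Big(\sum_{k=1}^n\rho_x(e_k)^2\Big)^{1/2},\qquad M(x)=\min\sum_{k=1}^n\rho_x(e_k),
\]
where the maximum and the minimum are taken over all frames. A countable dense set of frames gives the same supremum and infimum, so $N$ and $M$ are measurable.

\begin{theorem}\label{twosided}
If $u\notin\A$, then $F^-(u)=\infty$. If $u\in\A$, then
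\[
\int_\Om N\,d\mu_u\le F^-(u)\le F^+(u)\le\int_\Om M\,d\mu_u .
\]
\end{theorem}

Since $M\le\sqrt n\,N$, it follows that $F^+\le\sqrt n\,F^-$ for every potential.

\begin{proof}[Proof of the lower bound]
Let $\e_j\to0$ and $u_j\to u$ in $L^1$, and suppose that $F_{\e_j}(u_j)$ has a finite limit. After passing to a subsequence, $u_j\to u$ a.e., and the energy densities converge weakly--$*$ in $\Om$ to a measure $\lambda$ with $\lambda(\Om)\le\lim F_{\e_j}(u_j)$. Fatou's lemma gives $W(u)=0$ a.e. Dominated convergence gives $\p_i\circ u_j\to\p_i\circ u$ in $L^1$.

For a unit vector $e$, the map $u_j$ is locally absolutely continuous on almost every line parallel to $e$. By \eqref{lip}, so is $\p_i\circ u_j$, and
\[
|\partial_e(\p_i\circ u_j)|\le2\sqrt{W(u_j)}\,|\partial_eu_j|\in L^1(\Om).
\]
Thus, for any frame and any indices $i_1,\dots,i_n$,
\[
\Big(\sum_k|\partial_{e_k}(\p_{i_k}\circ u_j)|^2\Big)^{1/2}\le2\sqrt{W(u_j)}\,|\nabla u_j|\le\e_j|\nabla u_j|^2+\frac{W(u_j)}{\e_j}.
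\]
In the limit, the distribution $\big(D_{e_k}(\p_{i_k}\circ u)\big)_{k=1}^n$ is a vector measure whose total variation is at most $\lambda$. Taking all the indices equal shows that $u\in\A$. For general indices we obtain
\[
\Big(\sum_k|g_{i_k}\cdot e_k|^2\Big)^{1/2}\mu_u\le\lambda .
\]
The supremum over all indices and over a countable dense set of frames gives $N\mu_u\le\lambda$.
\end{proof}

\begin{proof}[Proof of the upper bound]
Let $u\in\A$ and write $\mu=\mu_u$. We choose a Borel representative of $u$ with all its values in $Z$. In the first three steps we prove that
\begin{equation}\label{interior}
F^+(u;\Om')\le\int_\Om M\,d\mu\qquad\text{for every open }\Om'\Subset\Om .
\end{equation}

\emph{Step 1. Choice of frames.} Fix $\eta>0$. There is a Borel field of frames $(e_k(x))$, taking finitely many values, with $\sum_k\rho_x(e_k(x))\le M(x)+\eta$ for $\mu$--a.e.\ $x$. Inside its level sets, choose compact sets whose union has complement of $\mu$--measure at most $\eta$.

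Take a cubic grid whose hyperplanes are $\mu$--null, and let $Q_a$ be its closed cubes which meet $\overline{\Om'}$. The interior $U$ of $\bigcup_aQ_a$ contains $\overline{\Om'}$. If the grid is fine enough, each $Q_a$ lies in $\Om$ and meets at most one of the compact sets. Assign to $Q_a$ the frame $(e^a_k)$ of that compact set, or any frame if there is none. Then
\begin{equation}\label{frames}
\sum_a\sum_k\int_{Q_a}\rho_x(e_k^a)\,d\mu\le\int_\Om M\,d\mu+\eta\,(\mu(\Om)+n).
\end{equation}

\emph{Step 2. Sampling.} Let $y^a$ be independent random points, uniformly distributed in $[0,1)^n$. For small $h>0$, tile $\R^n$ by cubes of side $h$ with axes $e^a_k$, centered at the points of the lattice
\[
L_a=\Big\{h\sum_k(y^a_k+l_k)\,e^a_k:\ l\in\mathbb Z^n\Big\}.
\]
Let $c_a(x)$ be the center of the tile containing $x$, and define
\[
w(x)=u(c_a(x))\qquad\text{for }x\in Q_a .
\]
This map takes values in $Z$ and is constant on each of finitely many convex polytopes. Let $T(w)$ be the integral of $d(w^+,w^-)$ over the interfaces between these polytopes in $U$.

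For fixed $x$, the point $c_a(x)$ is uniformly distributed in a cube of side $h$ centered at $x$. By the continuity of translations in $L^1$,
\begin{equation}\label{l1}
\E\|w-u\|_{L^1(U)}\to0\qquad\text{as }h\to0.
\end{equation}

Put $s=\sqrt n\,h$. The faces inside $Q_a$ which are normal to $e_k^a$ contribute to $T(w)$ at most
\[
h^{n-1}\sum_{c\in L_a\cap(Q_a)_s}d\big(u(c+he_k^a),u(c)\big).
\]
By Lemma \ref{transl}, the expectation of this sum is
\[
\frac1h\int_{(Q_a)_s}d\big(u(x+he^a_k),u(x)\big)\,dx\le\int_{(Q_a)_{3s}}\rho_x(e^a_k)\,d\mu .
\]
The right side tends to $\int_{Q_a}\rho_x(e_k^a)\,d\mu$ as $h\to0$.

Now let $\Sigma$ be a common face of two cubes $Q_a$ and $Q_b$. For $x\in\Sigma$, the points $c_a(x)$ and $c_b(x)$ are independent, and both lie in $B(x,s)$. Therefore
\begin{align*}
\E\int_\Sigma d\big(u(c_a),u(c_b)\big)\,d\h^{n-1}
&\le\frac{C}{h^{n+1}}\int_{|\xi|<2s}\int_{(\Sigma)_s}d\big(u(z+\xi),u(z)\big)\,dz\,d\xi\\
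&\le C\mu\big((\Sigma)_{4s}\big),
\end{align*}
again by Lemma \ref{transl}. This tends to $C\mu(\Sigma)=0$.

We conclude that $\limsup_{h\to0}\E\,T(w)$ is bounded by the left side of \eqref{frames}. By \eqref{l1} there are numbers $t_h\to\infty$ with $t_h\,\E\|w-u\|_{L^1(U)}\to0$. Choose a realization $w_h$ for which $T(w)+t_h\|w-u\|_{L^1(U)}$ does not exceed its expectation. Then $w_h\to u$ in $L^1(U)$, and
\begin{equation}\label{sample}
\limsup_{h\to0}T(w_h)\le\int_\Om M\,d\mu+\eta\,(\mu(\Om)+n).
\end{equation}

\emph{Step 3. Transition layers.} Fix $w=w_h$. We claim that $F^+(w;\Om')\le T(w)$. The construction is the usual one for polyhedral partitions \cite{baldo}; we recall it to show that it uses nothing about $Z$.

Extend $w$ outside $U$ by a constant in $Z$. Then $w$ is constant on the cells of a finite arrangement of hyperplanes. Consider a face of the arrangement, with values $p$ and $q$ on its two sides, and let $\tau>0$. Take an almost minimizing curve for $d(p,q)$ and traverse it with speed $\sqrt{W+\delta}$, where $\delta>0$ is small. This gives a Lipschitz map $\vartheta:\R\to\R^m$, equal to $p$ on $(-\infty,-R]$ and to $q$ on $[R,\infty)$, such that
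\[
\int_\R\big(|\vartheta'|^2+W(\vartheta)\big)\,dt\le d(p,q)+\tau .
\]
We may use the same $R$ for all faces.

Let $X$ be the union of the pairwise intersections of the hyperplanes. If $L$ is large and $\e$ is small, the $2R\e$--neighborhoods of the hyperplanes are pairwise disjoint outside $(X)_{L\e/2}$. For $x\notin(X)_{L\e}$ within distance $R\e$ of a face, put $w_\e(x)=\vartheta(t/\e)$, where $t$ is the signed distance from $x$ to that face. At the other points outside $(X)_{L\e}$ put $w_\e=w$.

This map is bounded by $C$ and has Lipschitz constant at most $C/\e$. Extend it to $(X)_{L\e}$ with bounds of the same form. Since $|(X)_{L\e}\cap\Om'|=O(\e^2)$, the energy in this set is $O(\e)$. Hence $w_\e\to w$ in $L^1(\Om')$ and
\[
\limsup_{\e\to0} F_\e(w_\e;\Om')\le T(w)+C_w\tau,
\]
where $C_w$ is the total area of the faces in $U$. Letting $\tau\to0$ proves the claim. Now \eqref{interior} follows from \eqref{sample} and the lower semicontinuity of $F^+(\cdot\,;\Om')$, because $\eta$ is arbitrary.

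\emph{Step 4. The boundary.} Since $\Om$ is Lipschitz, there is a smooth compactly supported vector field which points strictly inward along $\partial\Om$. Its flow $\Xi_s$ satisfies $\Xi_s(\Om)\Subset\Om$ for small $s>0$. A change of variables gives
\[
F_\e(v\circ\Xi_s;\Om)\le(1+Cs)\,F_\e(v;\Xi_s(\Om)).
\]
By \eqref{interior}, $F^+(u\circ\Xi_s)\le(1+Cs)\int_\Om M\,d\mu$. As $s\to0$ we have $u\circ\Xi_s\to u$ in $L^1$, and lower semicontinuity completes the proof.
\end{proof}

\begin{cor}\label{rankcor}
Let $u\in\A$. If $u$ has rank one, then $F^-(u)=F^+(u)=F_0(u)$. Otherwise $F^-(u)>F_0(u)$.
\end{cor}
\begin{proof}
If the rank at $x$ is one, then $\rho_x(\xi)=|\nu\cdot\xi|$ for a unit vector $\nu$, and $N(x)=M(x)=1$. If the rank is larger, choose a unit vector $e_1$ with $\rho_x(e_1)=1$. Some $g_i(x)$ is not parallel to $e_1$, so there is a unit vector $e_2\perp e_1$ with $\rho_x(e_2)>0$. Hence $N(x)>1$.
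\end{proof}

\section{Proof of the $\Gamma$--convergence Criteria}\label{gproof}
It remains to relate the maps in $\A$ to the geometry of $K$. The first two lemmas give the sufficiency of the conditions in Theorem \ref{t1}, and the third gives their necessity.

\begin{lemma}\label{two}
If $K$ is purely $2$--unrectifiable, then every $u\in\A$ has rank one.
\end{lemma}
\begin{proof}
Write $\mu_u=\theta\,dx+\mu^s$ with $\mu^s$ singular, and fix two indices $i,j$. Lemma \ref{alb}, applied to $(\p_i\circ u,\p_j\circ u)$, shows that $g_i\wedge g_j=0$ holds $\mu^s$--a.e. The approximate gradient of $\p_i\circ u$ is $\theta g_i$. So it remains to prove that
\begin{equation}\label{wedge}
\nabla(\p_i\circ u)\wedge\nabla(\p_j\circ u)=0\qquad\text{a.e.\ in }\Om.
\end{equation}

Let $\mu^*$ be the maximal function of $\mu_u$, which is finite a.e. Let $B$ be a ball with $5B\subset\Om$. We apply the standard pointwise inequality for $BV$ functions to each $\p_k\circ u$ and use \eqref{sup}. For $x,x'\in B$ outside a null set, this gives
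\[
d(u(x),u(x'))\le C|x-x'|\,\big(\mu^*(x)+\mu^*(x')\big).
\]
Thus almost all of $\Om$ is covered by countably many compact sets $A$ on which $\pi\circ u$ is Lipschitz.

Fix such a set $A$, and let $f_k$ be a Lipschitz extension of $(\p_k\circ u)|_A$. Then $\nabla f_k=\nabla(\p_k\circ u)$ a.e.\ in $A$. If \eqref{wedge} fails on a subset of $A$ of positive measure, then one of the $2\times2$ minors of $\nabla(f_i,f_j)$ is nonzero on such a subset. By Fubini's theorem there is a $2$--plane $V$, parallel to a coordinate plane, such that the restriction of $(f_i,f_j)$ to $V$ has rank two on a subset of $A\cap V$ of positive area. Lemma \ref{area} gives $\h^2\big((\pi\circ u)(A\cap V)\big)>0$, contrary to the hypothesis.
\end{proof}

\begin{lemma}\label{one}
If $K$ is purely $1$--unrectifiable, then every $u\in\A$ has rank one and satisfies $F_0(u)=F_J(u)$.
\end{lemma}
\begin{proof}
Fix a coordinate direction. By the slicing theorems \cite[Section 3.11]{afp}, the variation of $(\p_i\circ u)_{i\le I}$ along the lines in this direction, measured in the maximum norm and integrated over the lines, is at most $\mu_u(\Om)$. Let $I\to\infty$. We find that on almost every line the right--continuous representatives of the functions $\p_i\circ u$ define a map $v$ of finite variation into $\ell^\infty$. Since $K$ is compact, $v$ takes all its values in $K$.

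Let $(a,b)$ be a component of the intersection of such a line with $\Om$, and put $s(t)=t+\operatorname{Var}(v;(a,t])$. The function $s$ is injective, and $v=f\circ s$ for a $1$--Lipschitz map $f$ from $s((a,b))$ to $K$. By hypothesis the range of $v$ is $\h^1$--null. Hence each $\p_i\circ v$ has Lebesgue null range. By the coarea formula, its derivative is concentrated on its jump set.

The diffuse part of a directional derivative is the integral of the diffuse parts of the slices \cite[Section 3.11]{afp}. Therefore no $D(\p_i\circ u)$ has a diffuse part, and $F_0(u)=F_J(u)$. In particular $\mu_u$ is singular, so $u$ has rank one by Lemma \ref{alb}.
\end{proof}

\begin{lemma}\label{converse}
Let $\ell\in\{1,2\}$, and suppose that $K$ is not purely $\ell$--unrectifiable. Then there is $u\in\A$ such that the approximate gradients $\nabla(\p_i\circ u)$ span a space of dimension $\ell$ on a set of positive Lebesgue measure.
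\end{lemma}
\begin{proof}
Since $K$ is complete, there are a compact set $A\subset\R^\ell$ and a Lipschitz map $f:A\to K$ with $\h^\ell(f(A))>0$. After a translation and a dilation of $A$, we may assume that $A\times B\subset\Om$ for a ball $B\subset\R^{n-\ell}$; the factor $B$ is absent if $n=\ell$. Let $L$ be the Lipschitz constant of $f$, and let $f_i$ be an $L$--Lipschitz extension of $\p_i\circ f$. Let $\iota:K\to Z$ be a Borel right inverse of $\pi$, for example the map which selects the lexicographically least point of each fiber.

Decompose $\R^\ell\setminus A$ into Whitney cubes $Q$ with sides $s_Q$, and let $a_Q$ be a point of $A$ nearest to $Q$. Define $v=\iota\circ f$ on $A$ and $v=\iota(f(a_Q))$ on $Q$. Then
\[
\p_i\circ v=f_i+\sum_Q\mathbf 1_Q\,\big(f_i(a_Q)-f_i\big)\qquad\text{a.e.},
\]
and $|f_i(a_Q)-f_i|\le CLs_Q$ on $Q$. It follows that
\[
|D(\p_i\circ v)|\le2L\,dy+CL\sum_Qs_Q\,\h^{\ell-1}|_{\partial Q}.
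\]
The right side does not depend on $i$. It is locally finite, because $s_Q\h^{\ell-1}(\partial Q)=2\ell|Q|$.

Consequently $u(x)=v(x_1,\dots,x_\ell)$ belongs to $\A$. Almost everywhere in $A$ we have $\nabla(\p_i\circ v)=\nabla f_i$, and the conclusion follows from Lemma \ref{area}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Outside $\A$, all of $F^-$, $F^+$, $F_0$ and $F_J$ are infinite. The two conditions on $K$ are therefore sufficient, by Corollary \ref{rankcor} and Lemmas \ref{two} and \ref{one}.

If $K$ is not purely $2$--unrectifiable, Lemma \ref{converse} gives a map $u\in\A$ which does not have rank one. Then $F^-(u)>F_0(u)$.

If $K$ is not purely $1$--unrectifiable, the same lemma gives $u\in\A$ for which $\mu_u$ has a nonzero absolutely continuous part. By \eqref{jump}, $F^-(u)\ge F_0(u)>F_J(u)$.
\end{proof}

\section{Smooth Potentials}\label{smooth}
Here we follow the proof of \cite[Theorem 1.2]{ffr}. That theorem assumes a $C^2$ Lagrangian, which excludes some of the cases we need, so we repeat the short argument. It rests on two known lemmas.

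\begin{lemma}[Norton \cite{norton}; see also \cite{ffr}]\label{morse}
Let $r\ge1$ be an integer, and let $W\in C^{r-1,1}_{\rm loc}(\R^m)$ vanish on $Z$. Then $Z$ is a countable union of sets $Z_j$, each contained in a $C^1$--embedded compact disk $B_j$ of dimension at most $m$, such that $|W(q)|\le C_j|p-q|^r$ for all $p\in Z_j$ and $q\in B_j$.
\end{lemma}

\begin{lemma}[Ferry \cite{ferry}; see {\cite[Appendix A]{ffr}}]\label{ferry}
Let $s>1$ and $A\subset\R^m$. If a map $f$ from $A$ to a metric space satisfies $d(f(p),f(q))\le C|p-q|^s$ for all $p,q\in A$, then $\h^{m/s}(f(A))=0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t2}]
By Theorem \ref{t1}, it suffices to show that $\h^2(K)=0$ in case (i) and that $\h^1(K)=0$ in case (ii).

The set $Z$ is a union of $O(h^{-m})$ subsets of diameter at most $h$. By \eqref{lip} and the continuity of $W$, their images in $K$ have diameter $o(h)$, uniformly. Hence $\h^m(K)=0$ for every potential. This proves (i) for $m\le2$ and (ii) for $m=1$.

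Now let $W\in C^{r-1,1}_{\rm loc}$, and decompose $Z$ as in Lemma \ref{morse}. Two points $p,q\in Z_j$ are joined in $B_j$ by a curve of length at most $C_j'|p-q|$. Integrating $2\sqrt W$ along it gives
\[
d(p,q)\le C''_j|p-q|^{1+r/2}.
\]
Lemma \ref{ferry}, applied to $\pi$ on each $Z_j$, shows that $\h^{2m/(r+2)}(K)=0$. We take $r=m-2$ for (i) and $r=2m-2$ for (ii).
\end{proof}

\section{A Potential with No $\Gamma$--limit}\label{example}
Both parts of Theorem \ref{t3} come from the following construction. The maps $f_j$ parametrize the sheets described in the introduction, and the map $\Phi$ serves as a calibration.

\begin{prop}\label{construction}
Let $1\le\ell<m$ and $1<\kappa\le2$, and let $B$ be the closed unit ball of $\R^\ell$. There exist
\begin{itemize}
\item a potential $W$, of class $C^r$ for all $r<2m/\ell-2$, with compact zero set and quadratic growth;
\item a Lipschitz map $\Phi\in C^1(\R^m;\R^\ell)$;
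\item numbers $w_j>0$, $j\geq 1$, with $w_{j+1}\le w_j/256$;
\item smooth maps $f_j:B\to\R^m$, converging uniformly to a map $f$,
\end{itemize}
with the following properties.
\begin{enumerate}[(a)]
\item $\|D\Phi\|\le2\sqrt W$ everywhere.
\item $\|D\Phi(p)\|\le\sqrt{W(p)}$ whenever $W(p)\notin\bigcup_j[w_j,4w_j]$.
\item For $y\in B$ we have $\Phi(f_j(y))=y$, $W(f_j(y))=w_j$, and
\[
\|Df_j(y)\|\le\frac{\kappa^2}{2\sqrt{w_j}}.
\]
\end{enumerate}
\end{prop}

We write the points of $\R^m$ as $(y,t)\in\R^\ell\times\R^{m-\ell}$, and we set
\[
Y(y,t)=y,\qquad S=\{(y,t):|t|_\infty<1\}.
\]
The building block is a map which folds the slab $S$ into itself and is infinitesimally close to a similarity. It is constructed in the appendix.

\begin{lemma}\label{fold}
There are constants $k_0\ge16$ and $C_0\ge1$ with the following property. Given $k\ge k_0$ and $0<\delta\le1/2$, put
\[
a=\frac14\Big(\frac{\delta}{C_0k}\Big)^{\ell},\qquad b=a\,k^{-(m-\ell)}.
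\]
Then there is a smooth injective map $G:\overline S\to\R^m$ such that, with $P=aG$:
\begin{enumerate}[(i)]
\item $P(\overline S)\subset\{|t|_\infty\le1/4\}$;
\item $|Y(P(y,t))-by|\le C$ on $\overline S$;
\item the singular values of $DG$ lie in $[e^{-m^2\delta},e^{m^2\delta}]$;
\item $|D^iG|\le C_i$ for every $i\ge1$.
\end{enumerate}
The constants $C$ and $C_i$ do not depend on $k$ or $\delta$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{construction}]
In this proof, constants do not depend on $j$.

\emph{Step 1. Nested slabs.} Choose $\delta\in(0,1/2]$ with $\exp(m^2\delta\sum_jj^{-2})\le\kappa$. For $j\ge1$, let $P_j=a_jG_j$ and $b_j$ be given by Lemma \ref{fold} with the parameters $k_j=k_0e^{2j}$ and $\delta_j=\delta/j^2$. Put
\begin{gather*}
\Psi_j=P_1\circ\dots\circ P_j,\qquad S_j=\Psi_j(S),\\
\alpha_j=a_1\cdots a_j,\qquad\beta_j=b_1\cdots b_j,\qquad\sigma_j=\beta_j/\alpha_j,
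\end{gather*}
with $\Psi_0=\mathrm{id}$ and $\alpha_0=\beta_0=1$. Then
\begin{equation}\label{scales}
\alpha_j=e^{-\ell j^2+o(j^2)},\qquad\beta_j=e^{-mj^2+o(j^2)}.
\end{equation}
We define $w_j=\kappa^2\sigma_j^2/4$. Since $\sigma_{j+1}/\sigma_j=k_{j+1}^{-(m-\ell)}\le1/16$, we have $w_{j+1}\le w_j/256$.

By (iii), the singular values of $D\Psi_j$ lie in $[\alpha_j/\kappa,\kappa\alpha_j]$. So $S_j$ is open, and $\Psi_j$ has a smooth inverse $\Theta_j:S_j\to S$. By (ii), $\Psi_j$ is proper on $\overline S$, so it maps closed sets to closed sets. By (i),
\begin{equation}\label{nested}
\overline{S_{j+1}}\subset\Psi_j\big(\{|t|_\infty\le1/4\}\big)\subset S_j.
\end{equation}
Let $S_\infty=\bigcap_jS_j$, which is a closed set.

We claim that
\begin{equation}\label{derivs}
|D^i\Theta_j|\le C_i\,\alpha_j^{-i}\qquad\text{for all }i\ge1.
\end{equation}
To see this, set $H_j(q)=\Theta_j(\alpha_jq)$. Then $\|DH_j\|\le\kappa$ and
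\[
H_j(q)=G_j^{-1}\big(a_j^{-1}H_{j-1}(a_jq)\big).
\]
By (iii) and (iv), $\|DG_j^{-1}\|\le2$, and the derivatives of $G_j^{-1}$ of each order are bounded uniformly in $j$. Let $i\ge2$, and suppose that the derivatives of $H_j$ of orders $1,\dots,i-1$ are bounded uniformly in $j$. Since $a_j\le1/4$, the chain rule gives
\[
\sup|D^iH_j|\le2a_j^{i-1}\sup|D^iH_{j-1}|+C\le\tfrac12\sup|D^iH_{j-1}|+C .
\]
Hence $\sup|D^iH_j|\le2C$ for all $j$, and \eqref{derivs} follows by induction on $i$.

Fix $t_*$ with $|t_*|_\infty=1/2$. Choose smooth functions $\chi(t)$ and $\zeta(t)$ with values in $[0,1]$ such that
\begin{gather*}
\operatorname{supp}\chi\subset\{|t|_\infty<1\},\qquad\chi=1\text{ on }\{|t|_\infty\le3/4\},\\
\operatorname{supp}\zeta\subset\{1/4<|t|_\infty<3/4\},\qquad\zeta(t_*)=1.
\end{gather*}
Regard them as functions on $S$. Let $\chi_j=\chi\circ\Theta_j$ and $\zeta_j=\zeta\circ\Theta_j$, extended by zero outside $S_j$. These functions are smooth on $\R^m$. By \eqref{derivs} and interpolation,
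\begin{equation}\label{cutoff}
\|\chi_j\|_{C^r(\R^m)}+\|\zeta_j\|_{C^r(\R^m)}\le C_r\,\alpha_j^{-r}\qquad\text{for all }r\ge0.
\end{equation}
By \eqref{nested}, $\chi_j=1$ on $S_{j+1}$. The support of $\zeta_j$ lies in $S_j\setminus\overline{S_{j+1}}$, and $\chi_j=1$ in a neighborhood of it.

\emph{Step 2. The map $\Phi$.} Let $\Phi_0=Y$ on $\R^m$, and let $\Phi_j=\beta_j\,Y\circ\Theta_j$ on $S_j$ for $j\ge1$. Then $\|D\Phi_j\|\le\kappa\sigma_j$. At a point $\Psi_j(y,t)$ of $S_j$, property (ii) gives
\[
|\Phi_j-\Phi_{j-1}|=\beta_{j-1}\,|b_jy-Y(P_j(y,t))|\le C\beta_{j-1}.
\]
Define
\[
\Phi=\Phi_0+\sum_{j\ge1}\chi_j\,(\Phi_j-\Phi_{j-1}).
\]
Both $\sigma_{j-1}$ and $\sigma_j$ are at most $\beta_{j-1}/\alpha_j$. So the $j$--th term is bounded by $C\beta_{j-1}$, and its gradient is bounded by $C\beta_{j-1}/\alpha_j$. By \eqref{scales}, the series converges uniformly together with its gradient. Thus $\Phi$ is $C^1$ and Lipschitz.

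Near a point of $S_j\setminus S_{j+1}$ we have $\Phi=\Phi_{j-1}+\chi_j(\Phi_j-\Phi_{j-1})$. Therefore, for a suitable constant $C_*\ge1$,
\begin{equation}\label{shell}
\|D\Phi\|^2\le\Lambda_j:=C_*\Big(\frac{\beta_{j-1}}{\alpha_j}\Big)^2\qquad\text{on }S_j\setminus S_{j+1}.
\end{equation}
Outside $S_1$ we have $\|D\Phi\|^2=1\le\Lambda_1$. Near $S_\infty$ the $j$--th partial sum equals $\Phi_j$, so $D\Phi=0$ on $S_\infty$. Finally, $\Phi=\Phi_j$ near the support of $\zeta_j$, so that
\begin{equation}\label{sheet}
\|D\Phi\|\le\kappa\sigma_j=2\sqrt{w_j}\qquad\text{on }\operatorname{supp}\zeta_j.
\end{equation}

\emph{Step 3. The sheets.} For $j\ge0$ let
\[
f_j(y)=\Psi_j(y/\beta_j,t_*).
\]
For $j\ge1$ we have $\zeta_j(f_j(y))=1$ and $\Phi(f_j(y))=y$. Moreover
\[
\|Df_j\|\le\frac{\kappa}{\sigma_j}=\frac{\kappa^2}{2\sqrt{w_j}}.
\]
By (i) and (ii), the points $P_j(y/\beta_j,t_*)$ and $(y/\beta_{j-1},t_*)$ of the convex set $S$ are at distance at most $C$. Applying $\Psi_{j-1}$ gives $|f_j-f_{j-1}|\le C\alpha_{j-1}$. Hence $f_j$ converges uniformly to a map $f$ with values in $S_\infty$, and all the sets $f_j(B)$ lie in one closed ball $B^*\subset\R^m$.

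\emph{Step 4. The potential.} Let $\psi\ge0$ be a smooth function which vanishes exactly on $B^*$ and equals $|p|^2$ for large $|p|$. Put $V_j=\sum_{i\ge j}\Lambda_i$, and note that $w_j\le\sigma_j^2\le\Lambda_j\le V_j$. Define
\[
V=\sum_{j\ge1}\Lambda_j(1-\chi_{j+1}),\qquad W=V-\sum_{j\ge1}(V_j-w_j)\,\zeta_j+\psi .
\]
By \eqref{scales}, both $\Lambda_j$ and $V_j$ have size $\exp(-2(m-\ell)j^2+o(j^2))$. By \eqref{cutoff}, the $C^r$ norms of the $j$--th terms of the two series are at most
\[
\exp\big((\ell r-2(m-\ell))j^2+o(j^2)\big).
\]
So $W\in C^r$ for all $r<2m/\ell-2$.

The function $V$ vanishes on $S_\infty$. It is at least $\Lambda_j$ outside $S_{j+1}$, and it equals $V_j$ on the support of $\zeta_j$. In particular $V\ge\|D\Phi\|^2$ everywhere, by \eqref{shell} and the lines after it.

Outside the supports of the $\zeta_j$ we have $W=V+\psi\ge\|D\Phi\|^2$, which gives (a) and (b) there. On the support of $\zeta_j$ we have $W\ge w_j$, so (a) follows from \eqref{sheet}. If in addition $W\notin[w_j,4w_j]$, then $W>4w_j$, and \eqref{sheet} gives (b).

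These observations also show that $W\ge0$, that its zero set is the nonempty compact set $S_\infty\cap B^*$, and that $W\circ f_j=w_j$ on $B$. Together with Step 3, this proves (c).
\end{proof}

We need one more fact. Let $\Pi$ be the $2\times n$ matrix of the projection $x\mapsto(x_1,x_2)$, so that $|\Pi|=\sqrt2$. The next lemma says that maps which approximate $\Pi x$ with nearly minimal total variation must have gradient close to $\Pi$ on a set of substantial measure. It is here that the rank of $\Pi$ matters.

\begin{lemma}\label{gap}
There is $c_0=c_0(n)>0$ with the following property. If $v_k\in H^1(\Om;\R^2)$ and $v_k\to\Pi x$ in $L^1$, then
\[
\liminf_{k\to\infty}\Big(\int_\Om|\nabla v_k|\,dx+|E_k|\Big)\ge(\sqrt2+c_0)|\Om|,
\]
where $E_k=\{x\in\Om:|\nabla v_k(x)-\Pi|\le1/4\}$.
\end{lemma}
\begin{proof}
For a $2\times n$ matrix $A$, let $A^\perp$ be its component orthogonal to $\Pi$. Since $\Pi$ has rank two, the linear map $a\mapsto(a\otimes\xi)^\perp$ is injective for each $\xi\ne0$. Hence, for compactly supported $v\in H^1(\R^n;\R^2)$, the gradient $\nabla v$ is obtained from $(\nabla v)^\perp$ by a Fourier multiplier which is smooth away from the origin and homogeneous of degree zero. Such a multiplier is of weak type $(1,1)$; see \cite[Chapters II and III]{stein}. Therefore
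\begin{equation}\label{weak}
\big|\{|\nabla v|>1/4\}\big|\le C_n\|(\nabla v)^\perp\|_{L^1}.
\end{equation}

Let $0<c_0<1$, and suppose that the conclusion fails. Along a subsequence,
\[
\int_\Om|\nabla v_k|\,dx+|E_k|\le(\sqrt2+c_0)|\Om|\le3|\Om|.
\]
Choose $\eta\in C_c^\infty(\Om;[0,1])$ equal to $1$ on an open set $\Om'$ with $|\Om'|\ge(1-c_0)|\Om|$. Define $R(A)=|A|-A:\Pi/\sqrt2$. This quantity is nonnegative, and $|A^\perp|^2\le2|A|\,R(A)$.

Integration by parts shows that $\int\eta\,\nabla v_k:\Pi/\sqrt2\,dx\to\sqrt2\int\eta\,dx$. Consequently
\[
\limsup_{k\to\infty}\Big(\int_\Om\eta\,R(\nabla v_k)\,dx+|E_k|\Big)\le(\sqrt2+c_0)|\Om|-\sqrt2\,|\Om'|\le3c_0|\Om| .
\]
By the Cauchy--Schwarz inequality,
\[
\limsup_{k\to\infty}\|\eta\,(\nabla v_k)^\perp\|_{L^1}\le5\sqrt{c_0}\,|\Om|.
\]

Apply \eqref{weak} to $\tilde v_k=\eta\,(v_k-\Pi x)$. We have $(\nabla\tilde v_k)^\perp-\eta(\nabla v_k)^\perp\to0$ in $L^1$, and $|\nabla\tilde v_k|>1/4$ on $\Om'\setminus E_k$. Since $|\Om'|\le|E_k|+|\Om'\setminus E_k|$, we obtain
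\[
1-c_0\le3c_0+5C_n\sqrt{c_0}.
\]
This is false if $c_0$ is small enough, depending only on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
A dilation of $\Om$ multiplies $\e$ and the energy by constants. We may therefore assume that $\Om$ lies in the unit ball. Apply Proposition \ref{construction}, with $\ell=2$ for part (i) and $\ell=1$ for part (ii). Set
\[
u_j(x)=f_j(x_1,\dots,x_\ell),\qquad u(x)=f(x_1,\dots,x_\ell),\qquad\e_j=\frac{2w_j}{\kappa^2\sqrt\ell}.
\]
Then $u_j\to u$ uniformly. By (c),
\begin{equation}\label{cheap}
F_{\e_j}(u_j)\le\Big(\e_j\frac{\ell\kappa^4}{4w_j}+\frac{w_j}{\e_j}\Big)|\Om|=\kappa^2\sqrt\ell\,|\Om| .
\end{equation}
Thus $F^-(u)\le\kappa^2\sqrt\ell\,|\Om|$. Also $\Phi(u(x))=(x_1,\dots,x_\ell)$.

\emph{Part (i).} We take $\kappa$ so close to $1$ that $\kappa^2\sqrt2<\sqrt2+c_0$, and we put $\e_j'=w_j/4$. For $U\in H^1(\Om;\R^m)$ write
\[
e=\e_j'|\nabla U|^2+\frac{W(U)}{\e_j'},\qquad A=\nabla(\Phi\circ U).
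\]
By (a),
\begin{equation}\label{calib}
|A|\le2\sqrt{W(U)}\,|\nabla U|\le e\qquad\text{a.e.}
\end{equation}
We claim that $e\ge|A|+1$ at almost every point where $|A-\Pi|\le1/4$. At such a point $1\le|A|\le2$, and at least one of three cases occurs.
\begin{itemize}
\item If $W(U)\ge w_j$, then $e\ge w_j/\e_j'=4$.
\item If $W(U)\le4w_{j+1}$, then \eqref{calib} gives $|\nabla U|^2\ge1/(16w_{j+1})$. Hence $e\ge w_j/(64w_{j+1})\ge4$.
\item If $4w_{j+1}<W(U)<w_j$, then (b) applies. It gives $|A|\le\sqrt{W(U)}\,|\nabla U|$, and so $e\ge2|A|$.
\end{itemize}
The claim holds in each case. Therefore
\[
F_{\e_j'}(U)\ge\int_\Om|\nabla(\Phi\circ U)|\,dx+\big|\{|\nabla(\Phi\circ U)-\Pi|\le1/4\}\big| .
\]

If $U_j\to u$ in $L^1$, then $\Phi\circ U_j\to\Pi x$ in $L^1$, because $\Phi$ is Lipschitz. Lemma \ref{gap} yields
\begin{equation}\label{dear}
\liminf_{j\to\infty}F_{\e_j'}(U_j)\ge(\sqrt2+c_0)|\Om| .
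\end{equation}
Combining \eqref{cheap} and \eqref{dear}, we find
\[
F^-(u)\le\kappa^2\sqrt2\,|\Om|<(\sqrt2+c_0)|\Om|\le F^+(u).
\]
So the $\Gamma$--limit does not exist. The potential is of class $C^r$ for all $r<m-2$.

\emph{Part (ii).} Take $\kappa=2$. The potential is of class $C^r$ for all $r<2m-2$, so $F_\e$ $\Gamma$--converges to $F_0$ by Theorem \ref{t2}(i). By \eqref{cheap}, $F_0(u)<\infty$. The map $u$ is continuous, so $F_J(u)=0$.

Property (a) gives $|\Phi(p)-\Phi(q)|\le d(p,q)$. Since $\Phi(u(x))=x_1$, the map $\pi\circ u$ is not constant. Hence $F_0(u)>0$.
\end{proof}

\begin{remark}
In part (i), the failure of convergence is also seen in minimum values. For all large $\lambda$, the numbers
\[
\inf_U\big\{F_\e(U)+\lambda\|U-u\|_{L^1}\big\}
\]
have no limit as $\e\to0$. Indeed, any limit would be at most $\kappa^2\sqrt2\,|\Om|$ by \eqref{cheap}. If the limit existed for arbitrarily large $\lambda$, a diagonal argument would contradict \eqref{dear} along a subsequence.
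\end{remark}

\section{Appendix}\label{app}
\begin{proof}[Proof of Lemma \ref{fold}]
We first fold a planar strip. Fix a smooth convex U--shaped curve, made of the half--lines $\{0\}\times(-\infty,0]$ and $\{w\}\times(-\infty,0]$ and of a cap of length $L$ joining their endpoints. After a dilation, we may assume that $w\ge4$, that the curvature is at most $1/2$, and that the closed normal segments of length $2$ centered on the curve are pairwise disjoint.

Let $k_0\ge16$ satisfy $k_0w-L\ge4$. For $k\ge k_0$, take the vertical segments $\{iw\}\times[0,kw-L]$, $i\in\mathbb Z$. Join consecutive segments by copies of the cap, alternately at the top and at the bottom. Let $\gamma$ be an arclength parametrization of the resulting curve, running to the right, with $\gamma(0)=0$. Let $\nu$ be its unit normal, and put
\[
g(s,t)=\gamma(s)+t\,\nu(s),\qquad(s,t)\in\R\times[-1,1].
\]

Two points of the curve at distance at most $2$ lie on a common copy of the U--shaped curve. Hence $g$ is injective. Its derivatives of each positive order are bounded independently of $k$, and the singular values of $Dg(s,t)$ lie in $[1-|t|,1+|t|]$. A segment together with a cap has length $kw$ and advances the first coordinate by $w$. So the components of $g$ satisfy
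\[
|g^1(s,t)-s/k|\le C_0,\qquad|g^2(s,t)|\le C_0k,
\]
with $C_0\ge1$ independent of $k$.

For $h\ge1$, define on $\R\times[-h,h]$ the rescaled map
\[
g_h(s,t)=\frac h\delta\,g\Big(\frac{\delta s}h,\frac{\delta t}h\Big).
\]
It is injective, and it takes values in $\R\times[-h',h']$, where $h'=C_0kh/\delta$. Its first component differs from $s/k$ by at most $h'$. The singular values of $Dg_h$ lie in $[1-\delta,1+\delta]\subset[e^{-2\delta},e^{2\delta}]$. Since $h/\delta\ge1$, its derivatives of each positive order are bounded independently of $k$, $\delta$ and $h$.

Now put $h_i=(C_0k/\delta)^i$. Starting from $\overline S$, we perform $\ell$ rounds of folding. In round $i$, we apply $g_{h_{i-1}}$ successively to the pairs of coordinates
\[
(y_i,t_1),\ (y_i,t_2),\ \dots,\ (y_i,t_{m-\ell}),
\]
each time leaving the other coordinates fixed. Before round $i$ all the coordinates of $t$ lie in $[-h_{i-1},h_{i-1}]$, and after it they lie in $[-h_i,h_i]$. So each map is applied within its domain.

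Let $G$ be the composition of these $\ell(m-\ell)$ maps. It is injective and satisfies (iv). It satisfies (iii) because $2\ell(m-\ell)\le m^2$. Each coordinate $y_i$ is folded $m-\ell$ times, so
\[
|Y(G(y,t))-k^{-(m-\ell)}y|\le Ch_\ell,\qquad G(\overline S)\subset\{|t|_\infty\le h_\ell\}.
\]
Since $a=1/(4h_\ell)$, the map $P=aG$ satisfies (i) and (ii).
\end{proof}

\end{document}
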